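\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\spa}{\operatorname{sp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cN}{\mathcal N}
\newcommand{\bB}{\mathbf B}
\newcommand{\E}{\mathbb E}

\title{Sparse unique clusters and generators of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small {\bf Abstract:} Let $G$ be a higher rank semisimple real Lie group with property (T). We prove that every torsion-free irreducible co-compact lattice in $G$ of covolume $v$ is generated by $O(v/(\log v)^c)$ elements, where $c=c(G)>0$. This makes the sublinear rank theorem of Fr\k{a}czyk, Mellick and Wilkens effective in terms of the volume alone, with no hypothesis on the injectivity radius and no congruence assumption. The bound comes from a finite volume version of the sparse unique infinite clusters of Greb\'ik and Recke. The proof uses neither Benjamini--Schramm convergence nor the Stuck--Zimmer theorem.

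For lattices of injectivity radius $\varrho$ in real rank $r$, we also obtain the bound $v\varrho^{-3(r-1)+o(1)}$. The best previous bound was $v\varrho^{-(r-1)/2+o(1)}$.}
\end{quote}

\section{Introduction}

Let $X=G/K$ be the symmetric space of a connected semisimple real Lie group $G$, which we always take to have trivial center and no compact factors. Let $M=\Gamma\backslash X$ be a compact manifold of volume $v$. Call a finite union $S\subset M$ of geodesic segments a \emph{unique cluster} if its preimage in $X$ is non-empty and connected. Equivalently, $S$ is connected and its loops generate $\Gamma$. We measure how sparse such a set can be by
\[
\spa(M):=\inf\big\{\vol(S^+)/v \,:\, S\subset M\text{ is a unique cluster}\big\},
\]
where $S^+$ is the $1$-neighborhood of $S$.

This is a finite volume counterpart of the sparse unique infinite clusters that Hutchcroft and Pete \cite{HP20} used to show that Kazhdan groups have cost $1$. Greb\'ik and Recke \cite{GR25} constructed such clusters as factors of iid when $G$ has higher rank and property (T). They showed that the uniqueness threshold of Poisson--Voronoi percolation on $X$ tends to zero with the intensity, building on the discovery of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23} that ideal Poisson--Voronoi cells in higher rank meet along unbounded walls. See \cite{DGKRW25,IM26} for later work on this threshold.

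A factor of iid construction on $X$ can be copied to $M$ only at scales at which $M$ looks like $X$. Our main result is a construction that takes place in $M$ itself, at scale $\log v$, whether or not $M$ looks like $X$ at that scale.

\begin{theorem}[Sparse unique clusters in finite volume]\label{main}
Suppose that $G$ has real rank $r\ge2$ and property (T). There are $C,c>0$ such that for every torsion-free irreducible co-compact lattice $\Gamma\subset G$, of covolume $v$,
\[
\spa(\Gamma\backslash X)\le \frac{C}{(\log(2+v))^{c}}.
\]
\end{theorem}

\begin{remark}[Role of the hypotheses]
Property (T) and irreducibility enter the construction only through the spectral bound \eqref{gap}. Some hypothesis of this kind is needed: for the product of a fixed hyperbolic surface with finite covers of another one, $\spa$ stays bounded away from zero. Arithmeticity is used once, to exclude extremely short closed geodesics. That step is unnecessary for covers of a fixed manifold.
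\end{remark}

\subsection{Applications to the rank of lattices}

Write $\rk(\Gamma)$ for the minimal number of generators of $\Gamma$. Its growth in the covolume is the finite counterpart of cost, and is one of the main reasons to ask whether $G$ has fixed price $1$ \cite{AGN17,AM22}.

Gelander \cite{Ge11} proved that $\rk(\Gamma)=O(v)$, and Ab\'ert, Gelander and Nikolov \cite{AGN17} conjectured that $\rk(\Gamma)=o(v)$ in higher rank simple groups. For non-uniform lattices in these groups, Lubotzky and Slutsky \cite{LS22} obtained $O(\log v)$, so the co-compact case is the difficult one. The conjecture was proved in \cite{FMW23} for torsion-free lattices and by Slutsky \cite{Sl26} in general. Both proofs use the Benjamini--Schramm convergence theorem of \cite{ABB17}, which rests on the Stuck--Zimmer theorem and a compactness argument. They give no rate for general lattices.

\begin{theorem}[Effective sublinear rank]\label{main:rank}
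In the setting of Theorem \ref{main}, there are $C,c>0$ depending only on $G$ such that
\[
\rk(\Gamma)\le \frac{C\,v}{(\log(2+v))^{c}}.
\]
\end{theorem}

The known rates are in terms of the injectivity radius $\varrho$ of $M$. Slutsky \cite{Sl26} proved that
\begin{equation}\label{slutsky}
\rk(\Gamma)\le C\,v\,\varrho^{-(r-1)/2}(\log\varrho)^2
\end{equation}
for large $\varrho$, which answers \cite[Question 6]{FMW23} up to the logarithmic factor. To reach Theorem \ref{main:rank} along this route, one would need the injectivity radius to be at least a power of $\log v$ at most points. This holds in congruence towers. To our knowledge it is not available for general lattices; see \cite{GMSY26} for recent effective results on the injectivity radius, which we do not use.

When $\varrho$ is large, a separate and shorter argument multiplies the exponent in \eqref{slutsky} by six. It needs neither property (T) nor irreducibility.

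\begin{theorem}[Large injectivity radius]\label{main:inj}
Suppose that $G$ has real rank $r\ge2$. There are $C,\varrho_0>0$ such that every compact manifold $\Gamma\backslash X$ of volume $v$ and injectivity radius $\varrho\ge\varrho_0$ satisfies
\[
\rk(\Gamma)\le C\,v\,\bigg(\frac{(\log\varrho)^2}{\varrho^{3}}\bigg)^{r-1}.
\]
\end{theorem}

In co-compact congruence towers $\varrho\ge c\log v$ by \cite{LLM}, so there $\rk(\Gamma)\le v(\log v)^{-3(r-1)+o(1)}$.

A unique cluster also encodes the lattice that it generates. This gives a counting result that does not require the congruence subgroup property.

\begin{corollary}[Counting subgroups]\label{cor:count}
Let $\Gamma_0$ be a lattice as in Theorem \ref{main}. For $n\ge2$, it has at most $\exp\big(C n(\log n)^{1-c}\big)$ subgroups of index $n$, where $C=C(\Gamma_0)$ and $c=c(G)>0$.
\end{corollary}

We do not compute the exponent $c$, and our proof gives a small one. Our bounds also remain far from the logarithmic bound known for non-uniform lattices; see Section \ref{sec:closing}.

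\subsection{Strategy of proof of the main result}

The arguments of \cite{FMW23,GR25,Sl26} attach each point to a distant Poisson nucleus. They then use that two nuclei can be joined at many places along a flat. If the injectivity radius is small, two things go wrong. A ball in $M$ may be exponentially smaller than a ball in $X$, so counting pairs of nuclei gives nothing. Moreover, the flats that join \emph{nearest} nuclei need not be typical, and they may wrap around a tiny part of $M$.

\medskip
{\noindent\bf Heights instead of distances.} We give up the Voronoi partition. The \emph{height} $I(x,y)$ is minus the logarithm of the density at $y$ of the endpoint of a random geodesic from $x$. It is modeled on the Green metric of a random walk \cite{BB07}. Each point chooses a nucleus below a given height, and then a random geodesic to it. Neighboring points choose independently. The choices are incoherent, but their law is dominated by the natural invariant measure, so the flats that arise are typical.

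\medskip
{\noindent\bf Property (T) gives descent.} Along a typical geodesic, the height relative to the endpoint drops quickly. After a short initial piece, the geodesic therefore stays in a set of small volume. We prove this by applying the spectral gap to square roots of densities, a standard way to bound entropy from below (compare \cite{Oz20}).

\medskip
{\noindent\bf Higher rank gives many crossings.} Consider a box of side $R$ in the flat that joins two nuclei. It has volume of order $R^r$, while the difference of the two heights ranges over an interval of length $O(R)$. For $r\ge2$, most points of the box therefore have many other points at which \emph{both} heights are essentially no larger. This pigeonhole argument replaces the unbounded walls of \cite{FMW23}. A sparse sprinkling hits one of these points, and we join the nuclei through it.

\subsection{Organization} Section \ref{sec:prelim} fixes notation. The two properties of heights that we need are stated in Section \ref{sec:statements} and proved in Section \ref{sec:proofs}. Theorem \ref{main} is proved in Section \ref{sec:sparse}, and its applications in Section \ref{sec:rank}. Section \ref{sec:rng} contains the proof of Theorem \ref{main:inj}, and Section \ref{sec:closing} lists open questions.

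\section{Symmetric spaces and their quotients}\label{sec:prelim}

The letters $C,c$ denote positive constants that depend only on $G$ and may change from line to line.

\subsection{Lie groups and symmetric spaces}

Let $o=K\in X$, let $d$ be the Riemannian distance, and let $[x,y]$ be the geodesic segment from $x$ to $y$. Fix a Cartan subspace $\fa$ with closed Weyl chamber $\fa^+$, and put $|b|=d(o,e^bo)$ for $b\in\fa$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\omega_1,\dots,\omega_r$ the dual basis of $\fa$. Let $2\rho$ be the sum of the positive roots with multiplicity. Write $N^+$ for the unipotent subgroup of the positive roots and $P^-$ for the minimal parabolic subgroup of the negative roots. Haar measure on $K$ has mass $1$.

Every pair $(x,y)\in X^2$ is a translate of $(o,e^bo)$ for a unique $b=\mu(x,y)\in\fa^+$. The map $\mu$ is $1$-Lipschitz in each variable \cite[Lemma 2.3]{Ka08}. Also $\mu(y,x)=\iota\mu(x,y)$, where the opposition involution $\iota$ is an isometry that preserves $\fa^+$ and $\rho$. There is $k_0\in K$ with $k_0e^{\iota b}k_0^{-1}=e^{-b}$ for all $b$. The polar integration formula \cite[Chapter I, \S5]{He84} reads
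\begin{equation}\label{polar}
\int_Xf=\int_K\int_{\fa^+}f(ke^bo)J(b)\,db\,dk.
\end{equation}
Here $J\circ\iota=J$ and $J(b)\le Ce^{2\rho(b)}$. If $\alpha_i(b)\ge1$ for all $i$, then $J(b)\ge ce^{2\rho(b)}$.

The next lemma says that two random Weyl chambers at a point lie close to opposite chambers of a single flat.

\begin{lemma}[Nearby flats]\label{lm:flat}
For $t\ge1$, let $K_t$ be the set of $k\in K$ of the form $k=nq$ with $n=n(k)\in N^+$, $q\in P^-$ and $d(o,no)\le t$. Then $K\setminus K_t$ has measure at most $Ce^{-ct}$. For $k\in K_t$ and $b\in\fa^+$,
\[
d\big(n(k)e^bo,e^bo\big)\le t\qquad\text{and}\qquad d\big(n(k)e^{-b}o,ke^{-b}o\big)\le t.
\]
\end{lemma}

\begin{proof}
On the open dense Bruhat cell $N^+P^-$, the matrix entries of $\operatorname{Ad}n(k)$ are rational functions of $k$. Hence $\|\operatorname{Ad}n(k)\|\le C/|\Delta(k)|$ for a polynomial $\Delta$ that does not vanish identically on the connected group $K$. For a non-zero analytic function, $\{|\Delta|\le\delta\}$ has measure at most $C\delta^c$. This gives the first claim.

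The function $s\mapsto d(ne^{sb}o,e^{sb}o)$ is convex and bounded on $[0,\infty)$, so it is non-increasing. The same holds for $s\mapsto d(e^{-sb}o,qe^{-sb}o)$. Both start at $d(o,no)=d(o,qo)\le t$.
\end{proof}

\subsection{Compact quotients}

Let $\Gamma$ be torsion-free and co-compact. Give $Z=\Gamma\backslash G$ the invariant measure of mass $v$, which projects to $\vol$ under the map $Z\ni z\mapsto zo\in M$. Let $\eps$ be the minimum of $1/2$ and the injectivity radius of $M$.

Fix a maximal $1$-separated set $\cN\subset M$, with preimage $\widetilde\cN\subset X$. Call two points of $\widetilde\cN$ \emph{adjacent} if their distance is at most $3$. In particular, each point is adjacent to itself. The resulting graph is connected. By volume comparison, its degrees are at most $C\eps^{-C}$, we have $|\cN|\le C\eps^{-C}v$, and a ball of radius $3$ in $M$ contains at most $C$ points of $\cN$.

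For $u\in\fa$, define an operator on $L^2(M)$ by $P_uf(zo)=\int_Kf(zke^uo)\,dk$. Suppose that $G$ has property (T) and $\Gamma$ is irreducible. Then every simple factor of $G$ has property (T), and it has no invariant vectors in $L^2(Z)$ other than the constants. The matrix coefficients of $K$-invariant vectors in such representations decay exponentially, uniformly in the representation \cite[Section 3]{KM99}. Thus there is $\kappa=\kappa(G)\in(0,1)$ with
\begin{equation}\label{gap}
\Big\|P_uf-\frac1v\int_Mf\Big\|_2\le Ce^{-4\kappa|u|}\,\|f\|_2\qquad(u\in\fa,\ f\in L^2(M)).
\end{equation}

\section{Heights and gates: statements}\label{sec:statements}

In Sections \ref{sec:statements} and \ref{sec:proofs} we assume \eqref{gap}, that $r\ge2$, that $v$ is large in terms of $G$, and that $\eps^{-1}\le\log v$. We use two scales,
\[
R=a\log v\qquad\text{and}\qquad L=\eta\log R.
\]
The constant $a>0$ is so small that each of the finitely many quantities $e^{CR}$ below is at most $v^{1/4}$. The constants $C$ in these quantities do not depend on $a$. The constant $\eta\in(0,1)$ is so small that a ball of radius $2L+2$ in $X$ has volume at most $CR^{1/4}$.

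For $x,y\in X$ with $b=\mu(x,y)$, define
\[
w(x,y)=w(b)=\exp\big(-2\rho(b)-(2|\rho|+2)(|b|-R)_+\big)
\]
and
\[
g(x,y)=\sum_{\gamma\in\Gamma}w(x,\gamma y),\qquad I(x,y)=-\log g(x,y).
\]
We call $I$ the \emph{height}. The function $\log w$ is symmetric and $C$-Lipschitz in each variable, and hence so is $I$. We have $I(x,x)\le0$. Both $g$ and $I$ descend to $M\times M$. By \eqref{polar},
\begin{equation}\label{mass}
\int_Mg(x,y)\,dy=\int_Xw(x,y)\,dy\le CR^r,\qquad \int_M\sqrt{g(x,y)}\,dy\le\int_X\sqrt{w(x,y)}\,dy\le e^{CR}.
\end{equation}
Put $V_x(\tau)=\vol\{y\in M: I(x,y)\le\tau\}$. By Fubini's theorem,
\begin{equation}\label{upper}
\int_{\mathbb R}e^{-\tau}V_x(\tau)\,d\tau=\int_Mg(x,y)\,dy\le CR^r.
\end{equation}
Our first statement is a matching lower bound.

\begin{proposition}[Volume of sublevel sets]\label{pr:volume}
For every $x\in M$ and $\tau\in[\kappa R,2\kappa R]$, we have $V_x(\tau)\ge cR^{r-1}e^\tau$.
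\end{proposition}

The second statement concerns the places through which two nuclei can be joined.

\begin{definition}
A point $p\in X$ is a \emph{gate} for $(x,y_0,y_1)\in X^3$ if, for $i=0,1$,
\[
I(q,y_i)\le I(x,y_i)-\kappa L/2\qquad\text{for all }q\in[p,y_i]\text{ with }d(p,q)\ge2L.
\]
The triple is \emph{flexible} if
\begin{itemize}
\item[(i)] every point within distance $4$ of $x$ is a gate, and
\item[(ii)] there are at least $\sqrt R$ gates whose images in $M$ are at pairwise distance greater than $2$.
\end{itemize}
\end{definition}

Let $\mathbf m$ be the measure $w(x,y_0)w(x,y_1)\,dx\,dy_0\,dy_1$ on the quotient of $X^3$ by the diagonal action of $\Gamma$. Its total mass is of order $vR^{2r}$.

\begin{theorem}[Most triples are flexible]\label{thm:flexible}
The triples that are not flexible have $\mathbf m$-measure at most $CvR^{2r-c}$.
\end{theorem}

\section{Heights and gates: proofs}\label{sec:proofs}

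\subsection{Proof of Proposition \ref{pr:volume}}

Write $x=zo$. Let $E_0=\{y\in M:I(x,y)\le\tau\}$ and $E=E_0^+$. Since $I$ is Lipschitz, \eqref{mass} gives $\vol(E)\le CR^re^\tau$.

Let $Q$ be the operator that averages over balls of radius $\eps$. It commutes with every $P_u$, because convolution of bi-$K$-invariant measures is commutative. Also $\mathbf 1_{E_0}\le Q\mathbf 1_E$. For a unit vector $\theta\in\fa^+$, Cauchy--Schwarz and \eqref{gap} therefore give
\[
P_{R\theta}\mathbf 1_{E_0}(x)\le QP_{R\theta}\mathbf 1_E(x)\le C\eps^{-C}\big(e^{-4\kappa R}\vol(E)^{1/2}+v^{-1/2}\vol(E)\big)\le\tfrac12.
\]
So for at least half of all $k\in K$, the function $s\mapsto I(x,zke^{s\theta}o)$ exceeds $\tau$ at $s=R$. This function is $C$-Lipschitz and is non-positive at $0$. For these $k$, it takes values in $[\tau-1,\tau]$ on a subset of $[cR,R]$ of length at least $c$.

Let $\theta$ range over a fixed compact set of unit vectors in the interior of $\fa^+$, of positive surface measure. Then $w(s\theta)J(s\theta)\ge c$ for $s\in[cR,R]$. Using \eqref{polar} and $db=s^{r-1}ds\,d\theta$, we obtain
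\[
\int_Mg(x,y)\,\mathbf 1\{\tau-1\le I(x,y)\le\tau\}\,dy\ge cR^{r-1}.
\]
The integrand is at most $e^{1-\tau}\mathbf 1_{E_0}(y)$, and the proposition follows. \qed

\subsection{Descent along typical geodesics}

Let $\bB=\{b\in\fa^+:|b|\le R\}$. Call $(z,b)\in Z\times\bB$ \emph{steep} if
\[
I(ze^{sb}o,ze^bo)\le I(zo,ze^bo)-\kappa L\qquad\text{for all }s\in[0,1]\text{ with }s|b|\ge L.
\]

\begin{lemma}[Descent]\label{lm:steep}
The pairs in $Z\times\bB$ that are not steep have measure at most $Ce^{-\kappa L}vR^r$.
\end{lemma}

\begin{proof}
For $u\in\fa^+$, set
\[
F_u(z,b)=\bigg(\frac{g(ze^{-u}o,ze^bo)}{g(zo,ze^bo)}\bigg)^{1/2}.
\]
We first show that
\begin{equation}\label{hellinger}
\int_Z\int_\bB F_u(z,b)\,db\,dz\le Ce^{-4\kappa|u|}vR^r+e^{CR}.
\end{equation}
Fix $t_0=t_0(G)$ such that $K_{t_0}$ has measure at least $1/2$. Put $\varpi=\sum_i\omega_i$ and $y=ze^{b+\varpi}o$, and let $f_y=\sqrt{g(\cdot,y)}$. For $k\in K_{t_0}$, Lemma \ref{lm:flat} and the Lipschitz property of $I$ give
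\[
F_u(zn(k),b)\le C\,\frac{f_y(zke^{-u}o)}{f_y(zo)}.
\]
Integrate over $z$, $b$ and $k\in K_{t_0}$. The map $z\mapsto zn(k)$ preserves the measure on $Z$. Hence the left side of \eqref{hellinger} is at most
\[
C\int_Z\int_\bB\frac{P_{-u}f_y(zo)}{f_y(zo)}\,db\,dz.
\]
We have $wJ\ge c$ on $\bB+\varpi$. By \eqref{polar} and unfolding, the last expression is at most
\[
C\int_M\int_Mg(x,y)\frac{P_{-u}f_y(x)}{f_y(x)}\,dy\,dx=C\int_M\langle f_y,P_{-u}f_y\rangle\,dy.
\]
By \eqref{gap} and \eqref{mass}, the inner product is at most $Ce^{-4\kappa|u|}R^r+e^{CR}/v$. This proves \eqref{hellinger}.

Now suppose that steepness of $(z,b)$ fails at $s$. Round the coordinates of $sb$ in the basis $(\omega_i)$ down to integers, and call the result $u$. Then $L-C\le|u|\le R$ and $b-u\in\bB$, since vectors of $\fa^+$ have non-negative inner products. Moreover $F_u(ze^u,b-u)\ge ce^{-\kappa L/2}$. By Markov's inequality, the measure of such pairs is at most
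\[
Ce^{\kappa L/2}\sum_u\big(e^{-4\kappa|u|}vR^r+e^{CR}\big)\le Ce^{-\kappa L}vR^r,
\]
where $u$ runs over the points of $\sum_i\mathbb Z\omega_i$ with $L-C\le|u|\le R$.
\end{proof}

\subsection{Two lemmas about flats}

Let $D=C_1\log R$ with a large constant $C_1$. Put $m=\lfloor R/D\rfloor$ and
\[
U=\Big\{D\sum_ij_i\omega_i\,:\,j_i\in\{0,\dots,m-1\}\Big\}.
\]
Call $z\in Z$ \emph{spread} if the points $ze^uo$ with $u\in U-U$ are at pairwise distance greater than $2$ in $M$.

\begin{lemma}[Typical flats do not collapse]\label{lm:spread}
The points of $Z$ that are not spread have measure at most $Cv/R$.
\end{lemma}

\begin{proof}
For $x\in\cN$, let $\chi_x$ be the indicator of the closed ball of radius $3$ about $x$ in $M$. Then $\sum_x\chi_x\le C$ and $\int\chi_x\le C$. By \eqref{gap}, the set of $z$ for which $zo$ and $ze^uo$ are within distance $2$ has measure at most
\[
\sum_{x\in\cN}\langle\chi_x,P_u\chi_x\rangle\le C\big(e^{-4\kappa|u|}v+1\big).
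\]
There are at most $CR^{2r}$ pairs of distinct elements of $U-U$, and their differences have norm at least $cD$. A union bound finishes the proof if $C_1$ is large.
\end{proof}

Let $\Omega=Z\times\bB\times\bB$. We think of $\xi=(z,b_0,b_1)\in\Omega$ as a flat with a marked point $zo$ and two endpoints $ze^{-b_0}o$ and $ze^{b_1}o$. Put
\[
I_0(\xi)=I(zo,ze^{-b_0}o),\qquad I_1(\xi)=I(zo,ze^{b_1}o).
\]
Call $\xi\in\Omega$ \emph{steep} if both $(z,b_1)$ and $(zk_0,\iota b_0)$ are steep. For $u\in\fa$, the map
\[
T_u(z,b_0,b_1)=(ze^u,b_0+u,b_1-u)
\]
preserves the measure on $Z\times\fa\times\fa$. It moves the marked point and fixes the endpoints. Say that $u\in U-U$ is an \emph{alternative} for $\xi$ if $T_u\xi$ is a steep element of $\Omega$ and
\[
I_i(T_u\xi)\le I_i(\xi)+1\qquad\text{for }i=0,1.
\]
The next lemma is the only step of the construction that uses higher rank.

\begin{lemma}[Many alternatives]\label{lm:alt}
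The set $\mathcal D$ of steep $\xi\in\Omega$ with fewer than $\sqrt R$ alternatives has measure at most $CvR^{2r-1/3}$.
\end{lemma}

\begin{proof}
Fix $\xi\in Z\times\fa\times\fa$, and consider those $u\in U$ for which $T_u\xi$ is a steep element of $\Omega$. Write $I_i(u)=I_i(T_u\xi)$. These functions are $C$-Lipschitz in $u$, and $U$ has diameter at most $CR$. Grouping the points $u$ by the integer part of $I_0(u)-I_1(u)$ thus produces at most $CR$ classes.

List each class in order of non-decreasing $I_0$. If $u'$ comes no later than $u$, then $I_0(u')\le I_0(u)$ and $I_1(u')\le I_1(u)+1$. So $u'-u$ is an alternative for $T_u\xi$, and the $j$-th point of a class has at least $j$ alternatives. It follows that
\[
\sum_{u\in U}\mathbf 1_{\mathcal D}(T_u\xi)\le CR^{3/2}.
\]
The left side vanishes outside $Z\times(\bB-U)\times(\bB+U)$, which has measure at most $CvR^{2r}$. Integrating over $\xi$ shows that $\mathcal D$ has measure at most $CvR^{2r}R^{3/2}m^{-r}$. Finally $m^r\ge m^2\ge cR^2/(\log R)^2$.
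\end{proof}

\subsection{Proof of Theorem \ref{thm:flexible}}

By \eqref{polar}, $\mathbf m$ is the image of the measure
\[
(wJ)(b_0)\,(wJ)(b_1)\,dz\,dk\,db_0\,db_1
\]
on $Z\times K\times\fa^+\times\fa^+$ under the map
\[
(z,k,b_0,b_1)\mapsto(x,y_0,y_1)=(zo,\,zke^{-b_0}o,\,ze^{b_1}o).
\]
Here the same lift of $z$ to $G$ is used in all three entries. Let $t=\eta'L$, where $\eta'\in(0,1/4)$ is a small constant chosen below. Discard the parameters for which one of the following occurs.
\begin{itemize}
\item[(a)] One of $b_0,b_1$ lies outside $\bB$. These have measure at most $CvR^{2r-1}$.
\item[(b)] $k\notin K_t$. These have measure at most $Ce^{-ct}vR^{2r}$.
\item[(c)] Neither (a) nor (b) occurs, but $\zeta=zn(k)$ is not spread, or $\xi=(\zeta,b_0,b_1)$ is not steep, or $\xi\in\mathcal D$.
\end{itemize}
For fixed $k$ the map $z\mapsto\zeta$ preserves measure, and $wJ\le C$. By Lemmas \ref{lm:steep}--\ref{lm:alt}, case (c) has measure at most $C(e^{-\kappa L}+R^{-1/3})vR^{2r}$. In total we have discarded measure at most $CvR^{2r-c}$.

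We show that every remaining triple is flexible. Work in $X$, and put $y_0'=\zeta e^{-b_0}o$ and $y_1'=\zeta e^{b_1}o$. By Lemma \ref{lm:flat}, the points $\zeta o,y_0',y_1'$ are within distance $t$ of $x,y_0,y_1$ respectively. Let $u$ be an alternative for $\xi$, and let $p'=\zeta e^uo$. Then
\[
I(p',y_i')\le I(\zeta o,y_i')+1\le I(x,y_i)+Ct.
\]

We claim that every $p$ with $d(p,p')\le2t$ is a gate. Let $q\in[p,y_i]$ satisfy $d(p,q)\ge2L$. By convexity of the distance, there is $q'\in[p',y_i']$ with $d(q,q')\le2t$. Then $d(p',q')\ge2L-4t\ge L$. Since $T_u\xi$ is steep,
\[
I(q,y_i)\le I(q',y_i')+Ct\le I(p',y_i')-\kappa L+Ct\le I(x,y_i)-\kappa L+Ct.
\]
Choose $\eta'$ so that the last error term is at most $\kappa L/2$. This proves the claim.

The alternative $u=0$ now gives (i), because $t\ge4$ for large $v$. There are at least $\sqrt R$ alternatives and $\zeta$ is spread, which gives (ii). \qed

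\section{Sparse unique clusters}\label{sec:sparse}

We prove the following form of the main result.

\begin{theorem}\label{thm:sparse}
Suppose that $r\ge2$ and that $M$ satisfies \eqref{gap}. Then
\[
\spa(M)\le C\eps^{-C}(\log(2+v))^{-c}.
\]
\end{theorem}

The segments between adjacent points of $\widetilde\cN$ project to a unique cluster, so $\spa(M)\le1$. We may therefore make the standing assumptions of Section \ref{sec:statements}.

\subsection{Construction of the random cluster}

Carry out the following three steps independently for $i=0$ and $i=1$.
\begin{itemize}
\item[(1)] Choose $\tau_i$ uniformly in $[\kappa R,2\kappa R]$.
\item[(2)] Let $\Pi_i$ be a Poisson point process on $M$ of intensity $(\log R)^2R^{1-r}e^{-\tau_i}$.
\item[(3)] For one point $x$ in each $\Gamma$-orbit of $\widetilde\cN$, choose uniformly a point of $\Pi_i\cap\{I(x,\cdot)\le\tau_i\}$, if there is one. Then choose one of its lifts $y$ with probability $w(x,y)/g(x,y)$, and call it $y_i(x)$. Extend by $y_i(\gamma x)=\gamma y_i(x)$.
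\end{itemize}
Independently, \emph{mark} each point of $\cN$, together with all its lifts, with probability $R^{-1/3}$.

By Proposition \ref{pr:volume}, $y_i(x)$ is undefined with probability at most $e^{-c(\log R)^2}\le C/R$. Its law on the complementary event has density at most
\begin{equation}\label{law}
\frac1{\kappa R}\int_{\kappa R}^{2\kappa R}\frac{\mathbf 1\{I(x,y)\le\tau\}}{V_x(\tau)}\,e^{I(x,y)}w(x,y)\,d\tau\le CR^{-r}w(x,y).
\end{equation}
For $h\ge0$, define the \emph{core}
\[
\mathcal C(h)=\big\{q\in M:\ I(q,y)\le\tau_i-h\text{ for some }i\in\{0,1\}\text{ and }y\in\Pi_i\big\}.
\]
By \eqref{upper},
\begin{equation}\label{core}
\E\vol\mathcal C(h)\le C(\log R)^2R^{-r}\int_M\int_{\mathbb R}e^{-\tau}V_y(\tau-h)\,d\tau\,dy\le C(\log R)^2e^{-h}v.
\end{equation}

Let $(x,x')$ be an ordered pair of adjacent points of $\widetilde\cN$, possibly equal. Call it \emph{good} if $y_0(x)$ and $y_1(x')$ are defined and $(x'',y_0(x),y_1(x'))$ is flexible for some $x''$ with $d(x,x'')<\eps$. Call it \emph{linked} if, in addition, such a triple has a gate $p$ within distance $1$ of a marked point. Call $x$ \emph{exceptional} if it belongs to an adjacent pair that is not linked.

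For a linked pair, we have $I(x'',y_0(x))\le\tau_0+C$ and $I(x'',y_1(x'))\le\tau_1+C$. Both $p$ and $x$ are gates. As $L$ is large, we conclude the following.
\begin{equation}\label{incore}
\parbox{0.85\textwidth}{Apart from their initial pieces of length at most $2L$, the segments $[p,y_0(x)]$, $[p,y_1(x')]$ and $[x,y_0(x)]$ project into $\mathcal C(\kappa L/4)$.}
\end{equation}

\begin{lemma}\label{lm:exceptional}
The expected number of $\Gamma$-orbits of exceptional points is at most $C\eps^{-C}vR^{-c}$.
\end{lemma}

\begin{proof}
Fix an adjacent pair $(x,x')$, and let $B$ be the open ball of radius $\eps$ about $x$. The choices of $y_0(x)$ and $y_1(x')$ are independent. By \eqref{law} and the Lipschitz property of $\log w$, their joint density is at most $CR^{-2r}w(x'',y_0)w(x'',y_1)$ for every $x''\in B$.

If both points are defined and the pair is not good, then $(x'',y_0(x),y_1(x'))$ is not flexible for any $x''\in B$. Averaging over $x''$, we see that this event has probability at most
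\[
C\eps^{-C}R^{-2r}\,\mathbf m\big(\text{non-flexible triples with first entry in }\Gamma B\big).
\]
The balls of radius $\eps$ about the points of $\cN$ are embedded and disjoint, and degrees are at most $C\eps^{-C}$. Sum over the orbits of pairs and apply Theorem \ref{thm:flexible}. Including the pairs with an undefined point, the expected number of orbits of pairs that are not good is at most $C\eps^{-C}vR^{-c}$.

For a good pair, the gates in (ii) lie within distance $1$ of at least $\sqrt R$ distinct points of $\cN$. The marks are independent of all other choices. So the pair fails to be linked with conditional probability at most $\exp(-R^{1/6})$. There are at most $C\eps^{-C}v$ orbits of pairs, and the lemma follows.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Let $\widetilde S\subset X$ be the union of the following segments.
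\begin{itemize}
\item[(A)] For each adjacent pair $(x,x')$ of non-exceptional points, take $[p,y_0(x)]$ and $[p,y_1(x')]$. Here $p$ is a gate as in the definition of a linked pair, chosen equivariantly.
\item[(B)] For each exceptional $x$ and each $x'$ adjacent to it, take $[x,x']$.
\item[(C)] For each non-exceptional $x'$ adjacent to an exceptional point, take $[x',y_0(x')]$.
\end{itemize}
This set is $\Gamma$-invariant, and its image $S\subset M$ is a finite union of segments.

\begin{claim}
The set $\widetilde S$ is connected.
\end{claim}

\begin{proof}
Put $\sigma(x)=x$ if $x$ is exceptional, and $\sigma(x)=y_0(x)$ otherwise. Every segment above is joined within $\widetilde S$ to some $\sigma(x)$. It thus suffices to join $\sigma(x)$ to $\sigma(x')$ when $x$ and $x'$ are adjacent.

If neither point is exceptional, (A) for the pair $(x,x')$ joins $y_0(x)$ to $y_1(x')$, and (A) for the pair $(x',x')$ joins $y_1(x')$ to $y_0(x')$. If exactly one is exceptional, use (B) and (C). If both are, use (B).
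\end{proof}

Hence $S$ is a unique cluster. We apply \eqref{incore} to the pairs in (A), and to the pairs $(x',x')$ for the points $x'$ in (C). It shows that $S^+$ is covered by
\begin{itemize}
\item the core $\mathcal C(\kappa L/4-C)$,
\item the balls of radius $2L+2$ about the marked points, and
\item for each orbit of exceptional points, the $1$-neighborhoods of at most $C\eps^{-C}$ segments of length at most $2L+3$.
\end{itemize}
Each neighborhood in the last item has volume at most $CL$. By \eqref{core}, the choice of $\eta$ and Lemma \ref{lm:exceptional},
\[
\E\vol(S^+)\le C\eps^{-C}v\Big((\log R)^2e^{-\kappa L/4}+R^{-1/3}R^{1/4}+LR^{-c}\Big).
\]
Since $L=\eta\log R$ and $R=a\log v$, the right side is at most $C\eps^{-C}v(\log v)^{-c}$. Some realization of $S$ satisfies the same bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Margulis' theorem, $\Gamma$ is arithmetic. The degree $n$ of its trace field is at most $C\log(2+v)$. Dobrowolski's bound on the Mahler measure \cite{Do79} shows that every closed geodesic of $M$ has length at least $c(\log(2+n))^{-3}$. For these two facts, see \cite{FHR22} and \cite[Section 10]{Ge04}. Consequently
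\begin{equation}\label{dob}
\eps^{-1}\le C\big(\log\log(20+v)\big)^3.
\end{equation}
The factor $\eps^{-C}$ in Theorem \ref{thm:sparse} is therefore absorbed by decreasing $c$.
\end{proof}

\section{Generators and subgroups}\label{sec:rank}

If $\Gamma$ acts freely on a connected graph, then it is a quotient of the fundamental group of the quotient graph. In particular, $\rk(\Gamma)$ is at most the number of orbits of edges.

\begin{proof}[Proof of Theorem \ref{main:rank}]
Let $S$ be a unique cluster with preimage $\widetilde S$. The points of $\widetilde\cN$ within distance $1$ of $\widetilde S$ span a $\Gamma$-invariant subgraph. It is connected, because the closed unit balls about these points cover the connected set $\widetilde S$ and each of them meets it.

To each vertex of the quotient graph, assign a ball of radius $\eps$ centered at a point of $S$ within distance $1$ of that vertex. These balls lie in $S^+$ and have overlap at most $C$. Hence the quotient graph has at most $C\eps^{-C}\vol(S^+)$ vertices and edges. Thus $\rk(\Gamma)\le C\eps^{-C}v\,\spa(M)$. Now apply Theorem \ref{main} and \eqref{dob}.
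\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
In this proof $C$ may depend on $\Gamma_0$. Let $D_0$ be the diameter of $\Gamma_0\backslash X$. Consider the Cayley graph of $\Gamma_0$ for the generators that move $o$ by at most $2D_0$.

Let $\Gamma\subset\Gamma_0$ have index $n$, and let $S\subset\Gamma\backslash X$ be a unique cluster given by Theorem \ref{main}. As above, the elements $\gamma\in\Gamma_0$ with $d(\gamma o,\widetilde S)\le D_0$ span a connected $\Gamma$-invariant subgraph. Its quotient by $\Gamma$ has at most $n'=Cn(\log n)^{-c}$ vertices. The labels of the closed paths at a vertex of this quotient form a conjugate of $\Gamma$.

Each generator defines a partial map of the vertex set, so there are at most $(n'+1)^{Cn'}$ such labeled graphs. Each conjugacy class contains at most $n$ subgroups. The bound follows.
\end{proof}

\section{Lattices with large injectivity radius}\label{sec:rng}

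We now prove Theorem \ref{main:inj}. In \cite{FMW23,Sl26}, two nuclei are joined when their cells or balls meet. We keep far fewer edges by using the \emph{relative neighborhood graph} of Toussaint \cite{To80}, which is related to Gromov's short generators \cite{Gr78}. In this graph an edge is dropped if it is the longest side of a triangle. Our treatment of the uncovered region follows \cite{Sl26}.

Let $s=c_1\varrho$ with $c_1>0$ small, and assume that $s$ is large. Let $A$ be a large constant, chosen below, and put
\[
\theta=\frac{A\log s}{s},\qquad s_*=\frac{s}{\sqrt{\log s}},\qquad \varphi(b)=(1-\theta)\,2\rho(b)+2\theta|\rho||b|.
\]
Define $\delta(x,y)=\varphi(\mu(x,y))$. The function $2\rho\circ\mu$ is a $G$-invariant metric, since $2\rho(\mu(o,ho))$ is the logarithm of the norm of $\operatorname{Ad}h$ on the exterior power of degree $\dim N^+$. So $\delta$ is a $G$-invariant metric as well, and it is uniformly bi-Lipschitz to $d$. Choose $c_1$ so that $\delta$-balls of radius $4s$ embed in $M$.

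Identify $\rho$ with a vector in the interior of $\fa^+$. Then
\begin{equation}\label{angle}
\varphi(b)-2\rho(b)=2\theta|\rho||b|\big(1-\cos\angle(b,\rho)\big)\ge0.
\end{equation}
This difference is bounded if $|b|$ is of order $s$ and $b$ is within distance $s_*$ of the ray through $\rho$. By \eqref{polar}, the volume $W(\ell)$ of a $\delta$-ball of radius $\ell$ therefore satisfies
\begin{equation}\label{ball}
W(\ell)\ge c\,s_*^{\,r-1}e^\ell\qquad(s/4\le\ell\le3s).
\end{equation}

Fix a small angle such that all vectors within this angle of $\rho$ form a closed cone which, apart from $0$, lies in the interior of $\fa^+$. Call a pair $(y,y')$ \emph{regular} if $\mu(y,y')$ belongs to this cone. The \emph{lune} of $(y,y')$ is the set of points whose $\delta$-distance to each of $y$ and $y'$ is less than $\delta(y,y')$.

\begin{lemma}[Lunes are large]\label{lm:lune}
The lune of a regular pair with $\delta(y,y')=\ell\in[s,3s]$ has volume at least $c\,s_*^{\,2(r-1)}e^{\ell/2}$.
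\end{lemma}

\begin{proof}
We may take $(y,y')=(o,e^bo)$. Let $u$ lie in the kernel of the differential of $\varphi$ at $b$, with $|u|\le s_*$. By regularity, $b/2\pm u\in\fa^+$. The function $\varphi$ is homogeneous, and its Hessian is at most $C\theta/s$ within distance $s_*$ of $b/2$. Hence
\[
\varphi(b/2\pm u)\le\ell/2+C\theta s_*^2/s\le\ell/2+C_2
\]
for a constant $C_2$. The open $\delta$-ball $B_u$ of radius $\ell/2-C_2$ about $e^{b/2+u}o$ thus lies in the lune. Write $W=W(\ell/2-C_2)$ for its volume.

Let $u$ range over a $1$-separated set of $N\ge cs_*^{\,r-1}$ such vectors. Matrix coefficients of $K$-invariant unit vectors in $L^2(G)$ are bounded by the Harish-Chandra function \cite{CHH88}, which decays exponentially. Therefore
\[
\vol(B_u\cap B_{u'})\le Ce^{-c|u-u'|}\,W.
\]
The function $\sum_u\mathbf 1_{B_u}$ thus has integral $NW$ and squared $L^2$-norm at most $CNW$. By Cauchy--Schwarz, its support has volume at least $cNW$. Now apply \eqref{ball}.
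\end{proof}

\begin{proof}[Proof of Theorem \ref{main:inj}]
Let $\Pi$ be a Poisson point process on $M$ of intensity $\lambda=e^{-s}$, with preimage $\widetilde\Pi$. Call $x\in\widetilde\cN$ \emph{covered} if some point of $\widetilde\Pi$ is within $\delta$-distance $s$ of it. In that case let $\sigma(x)$ be such a point, chosen equivariantly. Otherwise put $\sigma(x)=x$. By \eqref{ball}, each point is uncovered with probability at most $\exp(-cs_*^{\,r-1})$.

If $x,x'$ are adjacent and covered, then $\delta(\sigma(x),\sigma(x'))\le2s+C_3$ for a constant $C_3$. Call a pair of distinct points of $\widetilde\Pi$ \emph{short} if their $\delta$-distance is at most $2s+C_3$. Call it \emph{essential} if it is short and its lune contains no point of $\widetilde\Pi$. Short pairs have only finitely many different lengths. By induction on the length, every short pair is joined by a path of essential pairs.

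Form the graph whose edges are the essential pairs, together with the pairs $\{\sigma(x),\sigma(x')\}$ for which $x,x'$ are adjacent and not both covered. All points $\sigma(x)$ lie in one component, which is $\Gamma$-invariant. Since $\eps=1/2$ here,
\begin{equation}\label{count}
\rk(\Gamma)\le\E\,\#\{\text{orbits of essential pairs}\}+Cv\exp(-cs_*^{\,r-1}).
\end{equation}

The two points of a short pair have distinct images in $M$, and their lune embeds in $M$. By the Mecke equation, the expectation in \eqref{count} is at most
\[
\lambda^2v\int_{\delta(o,y)\le2s+C_3}\exp\big(-\lambda\vol(\text{lune of }(o,y))\big)\,dy.
\]
By \eqref{polar} and \eqref{angle}, the shell $\{\ell\le\delta(o,y)\le\ell+1\}$ has volume at most $Cs^{r-1}e^\ell$ for $\ell\le3s$. We split the integral into three parts.

The region $\delta(o,y)\le s$ contributes at most $Cvs^{r-1}e^{-s}$.

For $\ell\ge s$, \eqref{angle} shows that the non-regular part of the shell has volume at most $Cs^{r-1-c'A}e^\ell$, where $c'>0$ does not depend on $A$. These points contribute at most $Cvs^{r-1-c'A}$. Choose $A$ so that this is at most $Cvs^{-3(r-1)}$.

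For the regular part, put $x_\ell=\lambda s_*^{\,2(r-1)}e^{\ell/2}$. By Lemma \ref{lm:lune}, its contribution is at most
\[
Cv\,s^{r-1}s_*^{-4(r-1)}\sum_{\ell\in\mathbb Z}x_\ell^2e^{-cx_\ell}\le Cv\,s^{-3(r-1)}(\log s)^{2(r-1)}.
\]
The sum is bounded because $(x_\ell)$ is a geometric sequence of fixed ratio. Together with \eqref{count}, this proves the theorem.
\end{proof}

\section{Closing remarks}\label{sec:closing}

In both constructions the gain is polynomial in the distance to the nuclei, and this distance is $O(\log v)$. A power saving in $v$ would need a different mechanism.

\begin{question}
Let $G$ be a higher rank simple Lie group. Is there $c>0$ such that $\rk(\Gamma)=O(v^{1-c})$ for all co-compact lattices $\Gamma\subset G$? What happens for lattices that come from division algebras of prime degree?
\end{question}

The exponent in Theorem \ref{main} depends on the spectral gap, while the exponent in Theorem \ref{main:inj} does not.

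\begin{question}
Does $\rk(\Gamma)\le v(\log v)^{-3(r-1)+o(1)}$ hold for all irreducible lattices in higher rank, including lattices with torsion and groups without property (T)?
\end{question}

\begin{thebibliography}{99}\small

\bibitem{ABB17} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, On the growth of $L^2$-invariants for sequences of lattices in Lie groups, \emph{Ann. of Math.} 185 (2017).

\bibitem{AGN17} M.~Ab\'ert, T.~Gelander and N.~Nikolov, Rank, combinatorial cost, and homology torsion growth in higher rank lattices, \emph{Duke Math. J.} 166 (2017).

\bibitem{AM22} M.~Ab\'ert and S.~Mellick, Point processes, cost, and the growth of rank in locally compact groups, \emph{Israel J. Math.} 251 (2022).

\bibitem{BB07} S.~Blach\`ere and S.~Brofferio, Internal diffusion limited aggregation on discrete groups having exponential growth, \emph{Probab. Theory Related Fields} 137 (2007).

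\bibitem{CHH88} M.~Cowling, U.~Haagerup and R.~Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988).

\bibitem{DGKRW25} M.~D'Achille, J.~Greb\'ik, A.~Khezeli, K.~Recke and A.~Wilkens, Vanishing uniqueness thresholds in Voronoi percolation on products, preprint (2025).

\bibitem{Do79} E.~Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, \emph{Acta Arith.} 34 (1979).

\bibitem{FHR22} M.~Fr\k{a}czyk, S.~Hurtado and J.~Raimbault, Topological complexity of arithmetic locally symmetric spaces, arXiv:2202.13940.

\bibitem{FMW23} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens, Poisson--Voronoi tessellations and fixed price in higher rank, arXiv:2307.01194.

\bibitem{GMSY26} I.~Gekhtman, S.~Machado, O.~Solan and Y.~Yifrach, Applications of almost stationarity I: quantitative growth of injectivity radius and St\"uck--Zimmer theorem, arXiv:2608.01382.

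\bibitem{Ge04} T.~Gelander, Homotopy type and volume of locally symmetric manifolds, \emph{Duke Math. J.} 124 (2004).

\bibitem{Ge11} T.~Gelander, Volume versus rank of lattices, \emph{J. Reine Angew. Math.} 661 (2011).

\bibitem{GR25} J.~Greb\'ik and K.~Recke, Poisson--Voronoi percolation in higher rank, arXiv preprint (2025).

\bibitem{Gr78} M.~Gromov, Almost flat manifolds, \emph{J. Differential Geom.} 13 (1978).

\bibitem{He84} S.~Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem{HP20} T.~Hutchcroft and G.~Pete, Kazhdan groups have cost 1, \emph{Invent. Math.} 221 (2020).

\bibitem{IM26} M.~Irlbeck and T.~M\"uller, Non-vanishing uniqueness threshold for hyperbolic Poisson--Voronoi percolation in dimension at least three, arXiv:2607.17764.

\bibitem{Ka08} F.~Kassel, Proper actions on corank-one reductive homogeneous spaces, \emph{J. Lie Theory} 18 (2008).

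\bibitem{KM99} D.~Kleinbock and G.~Margulis, Logarithm laws for flows on homogeneous spaces, \emph{Invent. Math.} 138 (1999).

\bibitem{LLM} S.~Lapan, B.~Linowitz and J.~Meyer, Systole inequalities up congruence towers for arithmetic locally symmetric spaces, \emph{Comm. Anal. Geom.} 31 (2023).

\bibitem{LS22} A.~Lubotzky and R.~Slutsky, On the asymptotic number of generators of high rank arithmetic lattices, \emph{Michigan Math. J.} 72 (2022).

\bibitem{Oz20} N.~Ozawa, An entropic proof of cutoff on Ramanujan graphs, \emph{Electron. Commun. Probab.} 25 (2020).

\bibitem{Sl26} R.~Slutsky, Sparse random covers and growth of torsion in first homology, arXiv:2608.05037.

\bibitem{To80} G.~Toussaint, The relative neighbourhood graph of a finite planar set, \emph{Pattern Recognition} 12 (1980).

\end{thebibliography}

\end{document}
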